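\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\BOREL}{\mathtt{BOREL}}
\newcommand{\BC}{\mathtt{BAIRE}}
\newcommand{\Sig}{\mathbf\Sigma}
\newcommand{\Del}{\mathbf\Delta}
\newcommand{\Reach}{\mathrm{Reach}}
\newcommand{\Al}{\mathrm{Alarm}}
\newcommand{\Esc}{\mathrm{Esc}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Pow}{\mathcal P}

\title{The Baire hierarchy of local problems on free groups has length $\delta^1_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Weilacher showed that the finite levels of the Baire hierarchy of locally checkable labeling problems (LCLs) on $\F_2$ are distinct, and conjectured that they contain every Borel solvable LCL. We disprove this and determine the hierarchy exactly: an ordinal is the optimal Baire class of some LCL on $\F_2$ if and only if it is less than $\delta^1_2$. We also show that Borel solvability of LCLs on $\F_2$ is $\Sigma^1_2$-complete, that some LCL on $\F_2$ has a projective solution but no Borel one, and that every countable ordinal is the optimal Baire class of an LCL on some finitely generated group.
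\end{abstract}

\maketitle

\section{Introduction}

An \emph{LCL} on a countable group $G$ is a triple $\Pi=(\Lambda,D,\mathcal A)$, where $\Lambda$ is a finite set, $D\subseteq G$ is finite, and $\mathcal A\subseteq\Lambda^D$. A \emph{solution} on a free $G$-space $X$ is a map $\lambda:X\to\Lambda$ such that $(g\mapsto\lambda(gx))\in\mathcal A$ for all $x\in X$.

We write $\Pi\in\BOREL(G)$ if every free Borel action of $G$ on a standard Borel space has a Borel solution. We write $\Pi\in\BC_\alpha(G)$ if every free continuous action on a zero-dimensional Polish space has a solution of Baire class $\alpha$, that is, one whose fibers are $\Del^0_{1+\alpha}$. Every $\Pi\in\BOREL(G)$ lies in $\BC_\alpha(G)$ for some $\alpha<\omega_1$. We call the least such $\alpha$ the \emph{rank} of $\Pi$.

\subsection*{Previous results}
Weilacher \cite[Theorem 1.5]{W} proved that
\[\BC_n(\F_2)\subsetneq\BC_{n+1}(\F_2)\qquad\text{for all }n<\omega.\]
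To our knowledge this is the best previous result, and no LCL of infinite rank was known on any group. He asked for the least $\alpha$ with $\BC_\alpha(\F_2)=\BOREL(\F_2)$ \cite[Question 1]{W}. He conjectured that it is $\omega$, and indeed that all ranks on $\F_2$ are finite.

Several related decision problems are known to be hard. Continuous solvability of LCLs on $\Z^2$ is undecidable by Gao, Jackson, Krohne and Seward \cite{GJKS}. Reznik \cite{R} recently showed that constant-time solvability on trees is undecidable. Todor\v cevi\'c and Vidny\'anszky \cite{TV} showed that Borel $3$-colorability is $\Sig^1_2$-complete; there the problem is fixed and the Borel graph varies. For the question of deciding Borel solvability when the graphs are fixed and the finite problem varies, see \cite{GV}.

\subsection*{New results}
Let $\delta^1_2$ be the supremum of the order types of lightface $\Delta^1_2$ well-orderings of subsets of $\omega$. It is a countable limit ordinal, much larger than $\omega_1^{\mathrm{CK}}$. We work in ZFC.

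\begin{mainthm}\label{A}
An ordinal $\alpha$ is the rank of an LCL on $\F_2$ if and only if $\alpha<\delta^1_2$. Thus
\[\bigcup_{\beta<\alpha}\BC_\beta(\F_2)\subsetneq\BC_\alpha(\F_2)\qquad\text{for all }\alpha<\delta^1_2,\]
and the least $\alpha$ with $\BC_\alpha(\F_2)=\BOREL(\F_2)$ is $\delta^1_2$. The same holds for every countable nonabelian free group.
\end{mainthm}

\begin{mainthm}\label{B}
The set of finite descriptions of LCLs in $\BOREL(\F_2)$ is $\Sigma^1_2$-complete under computable many-one reductions. In particular, it is undecidable.
\end{mainthm}

\begin{mainthm}\label{C}
There is an LCL $\Pi\notin\BOREL(\F_2)$ which has, on every free Borel action of $\F_2$, a solution measurable with respect to the $\sigma$-algebra $\sigma(\Sig^1_1)$ generated by the analytic sets.
\end{mainthm}

\begin{mainthm}\label{D}
Every $\alpha<\omega_1$ is the rank of an LCL on some finitely generated group.
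\end{mainthm}

Theorems \ref{A}, \ref{D} and \ref{C} answer Questions 1, 4 and 5 of \cite{W}, respectively. We do not address Question 3 of \cite{W}, on $\Z^n$.

\subsection*{Method}
We translate arithmetical formulas into LCLs. First, Marks' determinacy lemma lets us prescribe ``input'' labels on an orbit. The intended input describes a grid $\Z^k$ and a real, and the solver must evaluate a formula on this grid. If the input is malformed, the solver may instead certify that fact.

The difficulty is that, in a free action, a Borel solver can distinguish points that represent the same grid cell, and might use this to forge a certificate. We prevent this by requiring certificates to be invariant under an extra generator $t$. On a suitable space, generic ergodicity forces each $t$-invariant label to depend only on the cell represented. Finally, Martin's cone theorem forces the solver to commit to a single real parameter, which may code a well-ordering.

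The use of Marks' lemma and of partial $2$-colorings of lines adapts ideas of \cite{W}. Lifting grid inputs to a tree, and letting the solver certify that an input is not a lift, appears for constant-time algorithms in \cite{R}; as noted there, those certificates can be forged once symmetry breaking is available. Spaces of homomorphisms from a tree are used for Borel lower bounds in \cite{BCG}.

\section{Preliminaries and inputs}

Let $F(G)$ be the free part of $(2^\omega)^G$ under the shift $(gx)(h)=x(hg)$. It is a dense $G_\delta$ set. We use the following results.

\begin{enumerate}
\item[(F1)] \cite[Corollaries 2.4 and 2.6]{W} An LCL is in $\BOREL(G)$, respectively $\BC_\alpha(G)$, if and only if it has a Borel, respectively Baire class $\alpha$, solution on $F(G)$. If $G\le G'$, then viewing an LCL on $G$ as an LCL on $G'$ does not change its membership in these classes.

\item[(F2)] \cite[Theorem 4.1, $n=1$]{W} There are $\Pi_0\in\BC_1(\F_2)$ and a set $\Lambda_*$ of its labels such that, for every Borel solution $\lambda$ on $F(\F_2)$, the set $\lambda^{-1}(\Lambda_*)$ is not clopen.

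\item[(F3)] (Marks \cite[Lemma 2.12, Remark 2.9]{M}, in the form of \cite[Lemma 4.4]{W}.) Let $\Gamma,\Delta$ be countable groups. Identify the alphabet of $F(\Gamma*\Delta)$ with $2^\omega\times2^\omega$, and let $A\subseteq F(\Gamma*\Delta)$ be Borel. Then either there is a continuous $\Gamma$-equivariant $f:F(\Gamma)\to A$ such that the first coordinate of $f(x)(1)$ is always $x(1)$, or there is a continuous $\Delta$-equivariant $f:F(\Delta)\to F(\Gamma*\Delta)\setminus A$.

\item[(F4)] (Montgomery; \cite[22.22]{K}.) If $X,Y$ are Polish and $A\subseteq X\times Y$ is $\Sig^0_\xi$, then $\{x:A_x\text{ is nonmeager}\}$ is $\Sig^0_\xi$.

\item[(F5)] (Martin \cite{Ma}.) Every Turing-invariant Borel set contains or is disjoint from a cone $\{z:z\ge_Tz^*\}$. Hence every Turing-invariant Borel map into $2^\omega$ is constant on a cone.
\end{enumerate}

\begin{lemma}[Prescribing inputs]\label{inputs}
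Let $\Gamma$ be a countable group and $G=\Gamma*\Delta_0*\dots*\Delta_{m-1}$, where each $\Delta_i\cong\F_2$. For $i<m$, let $\lambda_i$ be a Borel solution of $\Pi_0$ for the action of $\Delta_i$ on $F(G)$, and put $B_i=\lambda_i^{-1}(\Lambda_*)$. There is a continuous $\Gamma$-equivariant $f:F(\Gamma)\to F(G)$ with
\[f(x)\in B_i\iff x(1)(i)=1\qquad(i<m).\]
\end{lemma}

\begin{proof}
We show by induction on $m$ that, for any $N\ge m$, we can also make $f(x)(1)$ and $x(1)$ agree in their first $N$ bits. For $m=0$ take the identity.

For $m>0$, write $G=G'*\Delta_{m-1}$. Identify the alphabet of $F(G)$ with $2^\omega\times 2^\omega$ so that the first $N$ bits become the first $N$ bits of the first coordinate. Apply (F3) to
\[A=\{y\in F(G): y\in B_{m-1}\Leftrightarrow y(1)(m-1)=1\}.\]
In the second alternative, $\lambda_{m-1}\circ f$ is a Borel solution of $\Pi_0$ on $F(\Delta_{m-1})$. Its preimage of $\Lambda_*$ is the clopen set $\{x:f(x)(1)(m-1)=0\}$, contradicting (F2).

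So we get a continuous $G'$-equivariant $f_1:F(G')\to A$ preserving the first $N$ bits at the identity. The induction hypothesis, applied to $\lambda_i\circ f_1$ for $i<m-1$, gives $f_2:F(\Gamma)\to F(G')$. Take $f=f_1\circ f_2$.
\end{proof}

We describe LCLs by listing finitely many finite-valued labels, often viewed as sets, and finitely many conditions on their values near each point $x$. A label $L$ is \emph{$g$-invariant} if $L(gx)=L(x)$ for all $x$. It is \emph{$I$-invariant} if it is $g$-invariant for all $g\in I$.

\section{A certificate for reachability}

Let $I$ be a finite subset of a group, containing a distinguished element $t$. For sets $P,Q$ in a space on which the group acts, the constraint $\Reach_I(P,Q)$ has two auxiliary labels, $\ell$ with values in $\Z/4\Z$ and $c$ with values in $\{0,1\}$. It consists of the following conditions at each point $x$.
\begin{enumerate}
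\item[(R1)] If $x\in P$ then $x\in Q$. Also $x\in Q\Leftrightarrow gx\in Q$ for all $g\in I$.
\item[(R2)] $\ell(tx)=\ell(x)$, and $\ell(gx)-\ell(x)\ne2$ for all $g\in I$.
\item[(R3)] If $x\in Q\setminus P$, then $c(tx)\ne c(x)$, or $\ell(gx)=\ell(x)-1$ for some $g\in I\cup I^{-1}$.
\end{enumerate}

\begin{lemma}\label{reach}
Suppose the action is continuous on a zero-dimensional Polish space, and let $Q=\langle I\rangle P$. Then there are $\ell,c$ satisfying $\Reach_I(P,Q)$. They can be chosen as follows.
\begin{enumerate}
\item[(a)] If $P$ is $\Sig^0_\xi$, then $Q$ and the fibers of $\ell,c$ are $\Del^0_{\xi+1}$.
\item[(b)] If $P$ belongs to a $\sigma$-algebra preserved by the action, then $Q,\ell,c$ are measurable for it.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\ell=c=0$ off $Q$. For $x\in Q$, let $d(x)$ be the least number of letters other than $t^{\pm1}$ in a word over $I\cup I^{-1}$ that moves $x$ into $P$. Put $\ell=d\bmod 4$ on $Q$. Then (R1) and (R2) hold.

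Let $V_0=P$, and for $n\geq1$ let
\[V_n=\{x\in Q: d(gx)\le n-1\text{ for some }g\in I\cup I^{-1}\}.\]
The set $\{d=n\}$ is $t$-invariant, and each $t$-orbit in it meets $V_n$. At points of $\{d=n\}\cap V_n$, condition (R3) holds whatever $c$ is.

In case (a), the sets $\{d\le n\}$ and $V_n$ are $\Sig^0_\xi$; write $V_n=\bigcup_mV_{n,m}$ with $V_{n,m}\in\Del^0_\xi$. Otherwise put $V_{n,m}=V_n$. Given $x$ with $d(x)=n$, let $m$ be least such that $V_{n,m}$ meets $\langle t\rangle x$. Let $c(x)$ be the parity of the least $j\ge0$ with $t^jx\in V_{n,m}$. If there is no such $j$, use the parity of the least $j>0$ with $t^{-j}x\in V_{n,m}$. Then $c(tx)\ne c(x)$ unless $x\in V_{n,m}$, so (R3) holds.

Part (b) is clear from the construction. In case (a), each fiber of $\ell$ or $c$ is a countable union of finite Boolean combinations of $\Sig^0_\xi$ sets, so it is $\Sig^0_{\xi+1}$. There are finitely many fibers, so they are $\Del^0_{\xi+1}$.
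\end{proof}

\section{The LCL of a formula}\label{construction}

\subsection{Specifications}
A \emph{specification} is a first-order formula $\varphi$, built with $\neg,\wedge,\exists$, in a finite relational language. The language contains $=$, $\mathrm{Succ}$, $\mathrm{Pos}$, $Z$, and possibly some \emph{extra} symbols, each declared \emph{global} or \emph{local}.

Let $z\subseteq\Z$, and let $r$ and $y$ interpret the global and the local symbols, respectively, as relations on $\Z$. Write $M(z,r,y)$ for the resulting structure on $\Z$, in which $\mathrm{Succ}(m,m')$ means $m'=m+1$, $\mathrm{Pos}(m)$ means $m\ge0$, and $Z(m)$ means $m\in z$. We write $M\models\varphi$ if $\varphi$ holds under every assignment. Spaces of relations, including $\Pow(\Z)$, carry the product topology.

A \emph{realization} of $\varphi$ is a single $r$ together with a function $z\mapsto y(z)$ such that
\[M(z,r,y(z))\models\varphi\quad\text{for all }z\subseteq\Z.\]

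We can include global symbols for the graphs of addition and multiplication, and put their recursive definitions into $\varphi$. Since the universe is $\Z$ with its true successor, this forces the standard interpretations. So specifications can express any lightface arithmetical condition. We do this without further mention.

Fix a specification $\varphi$. Let $d\ge2$ bound the arities of its symbols. Rename the variables so that they lie among $v_{d+1},\dots,v_k$, where $k>d$. Let $\Gamma$ be the free group on
\[S=\{t,\ u,\ a_0,a_1,\dots,a_k,\ s_1,\dots,s_k\},\]
and let $G=\Gamma*\Delta_0*\dots*\Delta_k$ with each $\Delta_i\cong\F_2$. Put
\[J_i=S\setminus\{u,a_i,s_i\}\quad(1\le i\le k),\qquad J_0=J_1\setminus\{a_0\}.\]
We use $s_0$ as another name for $s_1$.

Informally, a point represents a pair $(n,z)\in\Z^k\times\Pow(\Z)$. The generator $t$ changes nothing, and $s_i$ adds the unit vector $e_i$ to $n$. For $i\geq1$, $a_i$ may change $n_i$ arbitrarily. The generator $a_0$ may change $z$, and $u$ may change everything.

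The LCL $\Pi_\varphi$ on $G$ has three layers.

\subsection{The input layer}
For $0\le i\le k$ there is a label $\lambda_i$, required to solve $\Pi_0$ for the action of $\Delta_i$. Put $B_i=\lambda_i^{-1}(\Lambda_*)$, and $O_i=B_i\setminus s_iB_i$ for $i\ge1$. For $i\ge 1$, the intended meanings of $B_i$ and $O_i$ are ``$n_i\ge0$'' and ``$n_i=0$''. That of $B_0$ is ``$n_1\in z$''. The other layers involve only the action of $\Gamma$.

\subsection{The test layer}
This layer has \emph{test sets}, which must satisfy the requirements below everywhere. Each test also declares some points to be \emph{alarms}. Alarms are permitted.
\begin{enumerate}
\item[(T1)] There is no test set. A point $x$ is an alarm if $B_i(gx)\ne B_i(x)$ for some $0\le i\le k$ and $g\in J_i$, or if $x\in B_i$ and $s_ix\notin B_i$ for some $i\ge1$.
\item[(T2)] For each $0\le i\le k$ and $\epsilon=\pm1$ there is a $J_i$-invariant test set $C_{i,\epsilon}$. A point $x$ is an alarm if $C_{i,\epsilon}(s_i^\epsilon gx)\ne C_{i,\epsilon}(s_i^\epsilon x)$ for some $g\in J_i$.
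\item[(T3)] For each $i\ge1$ there are $\{t,s_i\}$-invariant test sets $C_i^+$ and $C_i^-$, with $C_i^+\subseteq B_i$ and $C_i^-\cap B_i=\emptyset$. All their points are alarms.
\item[(T4)] There is a $\{t,s_1\}$-invariant test set $C$. A point $x$ is an alarm if $C(a_1x)\ne C(x)$.
\end{enumerate}
Empty test sets satisfy all the requirements. Membership in the set $\Al$ of alarms is determined locally by the labels. We add a set label $\Esc$ and impose $\Reach_S(\Al,\Esc)$. In particular, $\Esc$ is $\Gamma$-invariant.

\subsection{The formula layer}
There are set labels $E_{ij}$ for $1\le i<j\le k$, $D_U$ for each relation symbol $U$, and $Q_\psi$ for each subformula $\psi$ of $\varphi$. The following conditions are imposed \emph{only at points outside $\Esc$}.
\begin{enumerate}
\item[(L1)] All these sets are $t$-invariant. The set $E_{ij}$ is $s_is_j$-invariant, and it agrees with $O_j$ on $O_i$.
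\item[(L2)] $D_{=}=E_{12}$, $D_{\mathrm{Succ}}=s_2E_{12}$, $D_{\mathrm{Pos}}=B_1$ and $D_Z=B_0$. If $U$ is an extra symbol of arity $m$, then $D_U$ is $s_i$-invariant for $m<i\le k$. If $U$ is global, then $D_U$ is also $a_0$-invariant.
\item[(L3)] If $\psi$ is the atomic formula $U(v_{j_1},\dots,v_{j_m})$, then $Q_\psi$ is $\{s_1,\dots,s_d\}$-invariant, and it agrees with $D_U$ on $E_{1j_1}\cap\dots\cap E_{mj_m}$.
\item[(L4)] $Q_{\neg\psi}$ is the complement of $Q_\psi$, and $Q_{\psi\wedge\psi'}=Q_\psi\cap Q_{\psi'}$.
\item[(L5)] For each subformula $\exists v_j\psi$, the constraint $\Reach_{\{t,s_j,a_j\}}(Q_\psi,Q_{\exists v_j\psi})$ holds, with its own auxiliary labels.
\item[(L6)] Every point belongs to $Q_\varphi$.
\end{enumerate}

This completes the definition of $\Pi_\varphi$. The group $G$ is free of finite rank. Embed it in $\F_2=\langle a,b\rangle$ by sending its $i$th generator to $b^iab^{-i}$. Then $\Pi_\varphi$ is an LCL on $\F_2$, computable from $\varphi$. By (F1), its Borel solvability and its rank can be read off on $F(G)$.

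\section{From realizations to solutions}

Work on $X=F(G)$. By (F2) we can fix a solution of the input layer with $\Del^0_2$ fibers.

\begin{lemma}\label{chart}
The test layer has a solution such that, on $Y=X\setminus\Esc$, there are maps $n=(n_1,\dots,n_k):Y\to\Z^k$ and $z:Y\to\Pow(\Z)$ with the following properties.
\begin{enumerate}
\item[(i)] $n_i$ is $J_i$-invariant, and $n_i(s_ix)=n_i(x)+1$.
\item[(ii)] $z$ is $(S\setminus\{u,a_0\})$-invariant.
\item[(iii)] $x\in B_i\Leftrightarrow n_i(x)\ge0$ for $i\ge1$, and $x\in B_0\Leftrightarrow n_1(x)\in z(x)$.
\item[(iv)] For some finite $N$, all fibers of the labels of the first two layers, and all the sets $\{x\in Y:n_i(x)=m\}$ and $\{x\in Y:m\in z(x)\}$, are $\Del^0_N$ in $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
We discard $\Gamma$-orbits in four stages, arranging an alarm in each discarded orbit. Test sets are empty except where specified. For $0\le i\le k$ and $m\in\Z$, put $B_{i,m}=\{x:s_i^mx\in B_i\}$.

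\emph{Stage 1.} Discard the orbits containing a (T1) alarm. On the remaining orbits, each $B_{i,0}$ is $J_i$-invariant.

\emph{Stage 2.} Suppose some $B_{i,m}$ fails to be $J_i$-invariant on a remaining orbit. Then there is a triple $(i,m,\epsilon)$ such that $B_{i,m}$ is $J_i$-invariant on that orbit and $B_{i,m+\epsilon}$ is not. Take the first such triple in a fixed enumeration, and let $C_{i,\epsilon}=B_{i,m}$ on the orbit. This creates a (T2) alarm. Discard the orbit.

\emph{Stage 3.} On the remaining orbits, for $i\geq 1$, let $C_i^+=\bigcap_mB_{i,m}$ and let $C_i^-$ be the complement of $\bigcup_mB_{i,m}$. These sets satisfy the requirements of (T3), since $t\in J_i$. Discard the orbits that meet any of them.

In the orbits now remaining, for $i\geq1$, the set $B_i$ meets each $s_i$-orbit in a nonempty proper final segment. So we can define
\[n_i(x)=-\min\{m:x\in B_{i,m}\},\qquad z(x)=\{m:x\in B_{0,\,m-n_1(x)}\}.\]
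Properties (i) and (iii) hold. The map $z$ is $s_1$-invariant by its definition. It is $J_0$-invariant because $n_1$ and all the $B_{0,m}$ are. For (ii), only $a_1$-invariance is missing.

\emph{Stage 4.} If $z$ is not $a_1$-invariant on a remaining orbit, take the first $m$, in a fixed enumeration of $\Z$, such that $\{x:m\in z(x)\}$ is not $a_1$-invariant there. Use this set as $C$ on the orbit. This creates a (T4) alarm. Discard the orbit.

Let $Y$ be the union of the orbits that are left. It contains no alarms, so $\Esc:=X\setminus Y$ equals $\Gamma\cdot\Al$. All sets considered are defined from the translates of the $B_i$ with a bounded number of quantifiers over countable sets. They therefore lie in one finite level of the Borel hierarchy. Lemma~\ref{reach}(a) supplies the labels for $\Reach_S(\Al,\Esc)$, and (iv) follows.
\end{proof}

Given a realization $(r,y)$ of $\varphi$, put $M_x=M(z(x),r,y(z(x)))$ for $x\in Y$, and define
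\begin{equation}\label{honest}
\begin{aligned}
E_{ij}&=\{x\in Y:n_i(x)=n_j(x)\},\\
D_U&=\{x\in Y:M_x\models U(n_1(x),\dots,n_m(x))\},\\
Q_\psi&=\{x\in Y:M_x\models\psi[n(x)]\}.
\end{aligned}
\end{equation}
Here $m$ is the arity of $U$, and $[n]$ is the assignment $v_i\mapsto n_i$.

\begin{prop}\label{complete}
The sets \eqref{honest} satisfy (L1)--(L4) and (L6) on $Y$. Moreover $Q_{\exists v_j\psi}=\langle t,s_j,a_j\rangle Q_\psi$, so Lemma~\ref{reach} extends them to a solution of $\Pi_\varphi$. If $y$ is Borel, respectively $\sigma(\Sig^1_1)$-measurable, then the solution can be chosen to be so as well.
\end{prop}

\begin{proof}
By Lemma~\ref{chart}, on $Y$ the generator $t$ preserves $(n,z)$, the generator $s_i$ sends $(n,z)$ to $(n+e_i,z)$, and $a_0$ preserves $n$. Also $O_i\cap Y=\{n_i=0\}$. These facts give (L1)--(L4); for (L3), recall that $v_1,\dots,v_d$ do not occur in $\varphi$. Condition (L6) holds because $(r,y)$ is a realization.

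On a $\langle t,s_j,a_j\rangle$-orbit in $Y$, the maps $z$ and $n_i$ for $i\ne j$ are constant, while $n_j$ takes every integer value. This proves the formula for $Q_{\exists v_j\psi}$.

Finally, $n$ and $z$ are Borel, and both of the stated $\sigma$-algebras are closed under Borel preimages. So the sets \eqref{honest} are measurable, and Lemma~\ref{reach}(b) applies.
\end{proof}

\section{From solutions to realizations}\label{soundness}

\subsection{A space of well-formed inputs}
Let $W=\Z^k\times\omega$, with the discrete topology. For $g\in S$ define a relation $R_g$ on $W$, by declaring that $(n,\nu)\mathrel{R_g}(n',\nu')$ holds in the following cases:
\[
\begin{array}{ll}
g=t:& (n',\nu')=(n,\nu);\\
g=s_i:& (n',\nu')=(n+e_i,\nu);\\
g=a_i,\ i\ge1:& \nu'=\nu\text{ and }n'_j=n_j\text{ for all }j\ne i;\\
g=a_0:& n'=n;\\
g=u:&\text{always.}
\end{array}
\]
Let
\[\Hom=\{h\in W^\Gamma: h(\gamma)\mathrel{R_g}h(g\gamma)\text{ for all }\gamma\in\Gamma,\ g\in S\}.\]
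This set is closed and invariant under the shift $(\gamma h)(\delta)=h(\delta\gamma)$. Let $\Omega=\Hom\times F(\Gamma)$ with the diagonal action. Define $\pi:\Omega\to W$ by $\pi(h,x')=h(1)$, and put $\Omega_w=\pi^{-1}(w)$. Then $\pi(x)\mathrel{R_g}\pi(gx)$ for all $x\in\Omega$ and $g\in S$. Each $\Omega_w$ is clopen and $t$-invariant.

\begin{lemma}\label{mixing}\leavevmode
\begin{enumerate}
\item[(a)] If $w\mathrel{R_g}w'$, then the open set $\{x\in\Omega:\pi(x)=w,\ \pi(gx)=w'\}$ is nonempty.
\item[(b)] If $L$ is a finite-valued Borel function on $\Omega_w$ and $L(t^2x)=L(x)$ for comeager many $x$, then $L$ is constant on a comeager subset of $\Omega_w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the Cayley tree of $\Gamma$, with edges $\{\gamma,g\gamma\}$. Every point of $W$ has a successor and a predecessor under each $R_g$. So any map from a subtree to $W$ that respects the relations along its edges extends to an element of $\Hom$. This proves (a).

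For (b), let $h,h'\in\Hom$ satisfy $h(1)=h'(1)=w$, and let $T$ be a finite subtree containing $1$. For all large $m$, the subtrees $T$ and $Tt^m$ are disjoint. Define a map on the subtree $T\cup\langle t\rangle\cup Tt^m$ by using $h$ on $T$, the constant $w$ on $\langle t\rangle$, and $\delta t^m\mapsto h'(\delta)$ on $Tt^m$. These definitions agree on overlaps and respect the relations. An extension $h''\in\Hom$ agrees with $h$ on $T$, and $t^mh''$ agrees with $h'$ on $T$.

Thus $t$ is topologically mixing on $\{h\in\Hom:h(1)=w\}$. It is also mixing on $(2^\omega)^\Gamma$, and hence on the dense invariant subset $F(\Gamma)$. So $t$ is mixing on $\Omega_w$, and $t^2$ is topologically transitive there. Now apply the topological zero-one law \cite[8.46]{K}.
\end{proof}

Suppose a finite-valued Borel label $L$ on $\Omega$ is $t$-invariant on a comeager set. By (b) there is a unique function $\overline L$ on $W$ with $L=\overline L\circ\pi$ on a comeager set. Intersecting translates, we may take this comeager set to be $\Gamma$-invariant and the same for finitely many labels. By (a), a relation that holds between $L(x)$ and $L(gx)$ for comeager many $x$ holds between $\overline L(w)$ and $\overline L(w')$ whenever $w\mathrel{R_g}w'$. In particular, if $L$ is $g$-invariant on a comeager set, then $\overline L$ is $R_g$-invariant.

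\begin{lemma}\label{noforgery}
Let $t,a\in I\subseteq S$, where $R_a$ is an equivalence relation containing $R_g$ for all $g\in I$. Suppose Borel labels $P,Q,\ell,c$ on $\Omega$ satisfy $\Reach_I(P,Q)$ on a comeager set, and $P$ agrees with $\pi^{-1}(\overline P)$ on a comeager set, for some $\overline P\subseteq W$. Then $\overline Q$ is the $R_a$-saturation of $\overline P$.
\end{lemma}

\begin{proof}
By (R1), $\overline Q$ is defined, is $R_a$-invariant, and contains $\overline P$. Suppose that some $R_a$-class $K\subseteq\overline Q$ misses $\overline P$.

By (R2) for $g=a$, no two values of $\overline\ell$ on $K$ differ by $2$. So $\overline\ell[K]$ is a nonempty proper subset of $\Z/4\Z$, and there is $w\in K$ with $\overline\ell(w)-1\notin\overline\ell[K]$. For $x\in\Omega_w$ and $g\in I\cup I^{-1}$ we have $\pi(gx)\in K$. Hence (R3) forces $c(tx)\ne c(x)$ for comeager many $x\in\Omega_w$. Then $c(t^2x)=c(x)$ for comeager many $x\in\Omega_w$. By Lemma~\ref{mixing}(b), $c$ is constant on a comeager subset of $\Omega_w$, a contradiction.
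\end{proof}

\subsection{Reading off a realization}

\begin{prop}\label{sequences}
Suppose $\Pi_\varphi$ has a Baire class $\beta$ solution on $F(G)$. Then there are $\Sig^0_{1+\beta}$-measurable maps $\vec z\mapsto r(\vec z)$ and $\vec z\mapsto y_\nu(\vec z)$, $\nu\in\omega$, defined on $\Pow(\Z)^\omega$, such that
\[M(z_\nu,r(\vec z),y_\nu(\vec z))\models\varphi\quad\text{for all }\vec z\text{ and }\nu,\]
and $r(\vec z)$ is unchanged by permutations of the sequence $\vec z$.
\end{prop}

\begin{proof}
Apply Lemma~\ref{inputs} to the input layer of the solution, obtaining $f:F(\Gamma)\to F(G)$. Given $\vec z$, define subsets of $W$ by
\[\overline B_0=\{(n,\nu):n_1\in z_\nu\},\qquad\overline B_i=\{(n,\nu):n_i\ge0\}\quad(1\le i\le k).\]
Define $\theta_{\vec z}:\Omega\to F(\Gamma)$ by letting $\theta_{\vec z}(h,x')(\gamma)$ consist of the $k+1$ bits $\overline B_0(h(\gamma)),\dots,\overline B_k(h(\gamma))$, followed by the sequence $x'(\gamma)$. The image point is free because $x'$ is. The map is $\Gamma$-equivariant and jointly continuous in $\vec z$ and $(h,x')$.

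Pull all labels back to $\Omega$ along $f\circ\theta_{\vec z}$, keeping their names. They satisfy the test and formula layers, and $B_i=\pi^{-1}(\overline B_i)$ for all $i$.

\emph{Step 1: $\Esc$ is meager.} All test sets are $t$-invariant. Work on a $\Gamma$-invariant comeager set on which they all factor through $\pi$. We check that this set has no alarms.

There are no (T1) alarms, by the definition of the $\overline B_i$. For (T2), a subset of $W$ is $R_g$-invariant for all $g\in J_i$ exactly when membership depends only on $n_i$ (if $i\ge1$), or only on $(n_1,\nu)$ (if $i=0$). This property is preserved by translations of $\Z^k$, so there are no (T2) alarms. For (T3), the sets $\overline{C_i^\pm}$ are invariant under translation by $\pm e_i$ and lie in $\{n_i\geq0\}$ or $\{n_i<0\}$, so they are empty. For (T4), membership in $\overline C$ does not depend on $n_1$, so $\overline C$ is $R_{a_1}$-invariant.

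Thus $\Al$ is meager. Lemma~\ref{noforgery}, with $I=S$, $a=u$ and $\overline P=\emptyset$, shows that $\Esc$ is meager. So (L1)--(L6) hold on a $\Gamma$-invariant comeager set, and the sets $\overline E_{ij},\overline D_U,\overline Q_\psi\subseteq W$ are defined.

\emph{Step 2: the formula is evaluated correctly.} By (L1), $\overline E_{ij}$ is invariant under translation by $\pm(e_i+e_j)$, and it agrees with $\{n_j=0\}$ on $\{n_i=0\}$. So $\overline E_{ij}=\{n_i=n_j\}$.

By (L2), if $U$ has arity $m$, then membership in $\overline D_U$ depends only on $(n_1,\dots,n_m,\nu)$. For each $\nu$, these sets therefore define a structure $M_\nu$ on $\Z$. By (L2) again, $M_\nu$ has the form $M(z_\nu,r(\vec z),y_\nu(\vec z))$, where $r(\vec z)$ does not depend on $\nu$. We claim that
\[\overline Q_\psi=\{(n,\nu):M_\nu\models\psi[n]\}\]
for every subformula $\psi$. For $\psi=U(v_{j_1},\dots,v_{j_m})$, the invariance in (L3) lets us replace $n_1,\dots,n_m$ by $n_{j_1},\dots,n_{j_m}$, and at the resulting point $\overline Q_\psi$ agrees with $\overline D_U$. The Boolean steps follow from (L4). The step for $\exists v_j$ follows from (L5) and Lemma~\ref{noforgery} with $a=a_j$. This proves the claim, and (L6) gives $M_\nu\models\varphi$.

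\emph{Step 3: dependence on $\vec z$.} The set of pairs $(\vec z,x)$ such that $x$ lies in the pullback of $D_U$ is $\Del^0_{1+\beta}$. We have $w\in\overline D_U$ exactly when $D_U$ is nonmeager in $\Omega_w$, and $w\notin\overline D_U$ exactly when its complement is nonmeager in $\Omega_w$. By (F4), the set $\{\vec z:w\in\overline D_U\}$ is $\Del^0_{1+\beta}$. This gives the measurability.

Let $\rho$ be a permutation of $\omega$. The map $(n,\nu)\mapsto(n,\rho(\nu))$ preserves every $R_g$. It therefore induces a homeomorphism $\hat\rho$ of $\Omega$, which sends $\Omega_{(n,\nu)}$ onto $\Omega_{(n,\rho(\nu))}$ and satisfies $\theta_{\vec z}\circ\hat\rho=\theta_{\vec z\circ\rho}$. So the $\nu$th structure for $\vec z\circ\rho$ is the $\rho(\nu)$th structure for $\vec z$. In particular $r(\vec z\circ\rho)=r(\vec z)$.
\end{proof}

\begin{cor}\label{sound}
If $\Pi_\varphi\in\BC_\beta(\F_2)$, then $\varphi$ has a realization $(r^*,y)$ in which $y$ is $\Sig^0_{3+\beta}$-measurable.
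\end{cor}

\begin{proof}
Identify $\Pow(\Z)$ computably with $2^\omega$. Let $(\Phi_\nu)_{\nu\in\omega}$ list all Turing functionals, each infinitely often. Let $\sigma(z)_\nu$ be the set computed by $\Phi_\nu^z$ if this function is total and $\{0,1\}$-valued, and $\emptyset$ otherwise. The condition $m\in\sigma(z)_\nu$ is $\mathbf\Pi^0_2$ in $z$, so $\sigma:\Pow(\Z)\to\Pow(\Z)^\omega$ is $\Sig^0_3$-measurable. By induction on $\xi$, it pulls $\Sig^0_\xi$ sets back to $\Sig^0_{2+\xi}$ sets.

The sequence $\sigma(z)$ lists exactly the sets computable from $z$, each infinitely often. If $z\equiv_Tz'$, then $\sigma(z)$ and $\sigma(z')$ thus differ by a permutation. So, with $r$ as in Proposition~\ref{sequences}, the Borel map $r\circ\sigma$ is Turing-invariant. By (F5) it has a constant value $r^*$ on the cone above some $z^*$.

Fix $\nu$ such that $\sigma(z\oplus z^*)_\nu=z$ for all $z$, and put $y(z)=y_\nu(\sigma(z\oplus z^*))$. Then $(r^*,y)$ is a realization, and $y$ is $\Sig^0_{2+(1+\beta)}$-measurable.
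\end{proof}

Together, Proposition~\ref{complete} and Corollary~\ref{sound} give
\begin{equation}\label{transfer}
\Pi_\varphi\in\BOREL(\F_2)\iff\varphi\text{ has a realization }(r,y)\text{ with }y\text{ Borel}.
\end{equation}

\section{Proofs of Theorems \ref{A}, \ref{B} and \ref{C}}

We use the standard effective theory of Borel codes and of the classes $\Pi^1_1$ and $\Sigma^1_2$; see \cite{Mo}.

\subsection{Every rank is below $\delta^1_2$}\label{upper}
Let $\Pi$ be an LCL on $\F_2$. Consider the tuples of Borel codes, one for each label, which define a solution on $F(\F_2)$. They form a lightface $\Pi^1_1$ set, uniformly in $\Pi$. Indeed, being a Borel code is $\Pi^1_1$; membership and nonmembership in a coded set are $\Pi^1_1$; and being a solution adds only a universal quantifier over the arithmetical set $F(\F_2)$. In particular, $\BOREL(\F_2)$ is $\Sigma^1_2$.

By the Kond\^o--Addison basis theorem \cite[4E]{Mo}, every nonempty $\Pi^1_1$ set has a $\Delta^1_2$ member. So if $\Pi\in\BOREL(\F_2)$, some solution is coded by finitely many well-founded $\Delta^1_2$ trees. Their Kleene--Brouwer orderings are $\Delta^1_2$ well-orderings, so their heights are below $\delta^1_2$. Since $\delta^1_2$ is a limit ordinal, the rank of $\Pi$ is below $\delta^1_2$.

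\subsection{A recursion of prescribed length}
Fix a computable bijection $p\mapsto(p_0,p_1)$ from $\Z$ to $\omega^2$, and a computable bijection $\langle\cdot,\cdot\rangle:\Z^2\to\omega$. Given a relation $\prec$ on $\omega$ and a set $z\subseteq\Z$, consider the following condition on $H\subseteq\Z$:
\begin{equation}\label{rec}
p\in H\iff\exists q\,\big(q_0\prec p_0\ \wedge\ \langle p,q\rangle\in z\ \wedge\ q\notin H\big)\qquad(p\in\Z).
\end{equation}
Suppose $\prec$ is a strict well-ordering of $\omega$ of type $\alpha$. Let $|p|<\alpha$ be the position of $p_0$ in it. Each ordinal below $\alpha$ equals $|p|$ for infinitely many $p$. By recursion on $|p|$, condition \eqref{rec} has a unique solution $H_z$.

\begin{lemma}\label{levels}
Let $\mathcal H_p=\{z:p\in H_z\}$.
\begin{enumerate}
\item[(a)] $\mathcal H_p$ is $\Sig^0_{1+|p|}$.
\item[(b)] If $|p|=\xi\ge1$, then $\mathcal H_p\cap\Pow(\omega)$ is not $\Del^0_\xi$ in $\Pow(\omega)$.
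\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{rec} by induction on $|p|$.

For (b), take $A\subseteq2^\omega$ which is $\Sig^0_\xi$ but not $\Del^0_\xi$. Unfolding its definition gives a well-founded tree $T\subseteq\omega^{<\omega}$, with ordinals $\xi_\tau$, sets $A_\tau$ and clopen sets $K_\tau$ for $\tau\in T$, as follows. At the root, $\xi_\emptyset=\xi$ and $A_\emptyset=A$. The ordinals strictly decrease along branches. At leaves, $\xi_\tau=0$ and $A_\tau=\emptyset$. At other nodes, $A_\tau$ is $\Sig^0_{\xi_\tau}$ and
\[A_\tau=\bigcup_i\,(K_{\tau i}\setminus A_{\tau i}).\]
(If $\xi_\tau=1$, write $A_\tau$ as a union of clopen sets. If $\xi_\tau>1$, take $K_{\tau i}=2^\omega$.)

Choose distinct integers $p^\tau$ with $|p^\tau|=\xi_\tau$ and $p^\emptyset=p$. For $x\in2^\omega$ put
\[\zeta(x)=\{\langle p^\tau,p^{\tau i}\rangle:\tau i\in T,\ x\in K_{\tau i}\}.\]
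The map $\zeta:2^\omega\to\Pow(\omega)$ is continuous. By induction on $\xi_\tau$, we have $p^\tau\in H_{\zeta(x)}$ if and only if $x\in A_\tau$. So $A=\zeta^{-1}(\mathcal H_p)$, which proves (b).
\end{proof}

\subsection{Proof of Theorem \ref{A}}\label{proofA}
Rank $0$ is attained by a trivial LCL, and the other finite ranks are attained by \cite[Theorem 1.5]{W}. Let $\omega\le\alpha<\delta^1_2$, and fix a $\Delta^1_2$ strict well-ordering $\prec^*$ of $\omega$ of type $\alpha$.

Both $\prec^*$ and its complement are $\Sigma^1_2$, and $\Sigma^1_2$ is closed under number quantifiers. So the singleton $\{\prec^*\}$ is $\Sigma^1_2$. Choose an arithmetical $\vartheta$ such that, for every binary relation $\prec$ on $\Z$,
\[{\prec}={\prec^*}\iff\exists V\subseteq\Z\ \ \forall z\subseteq\Z\ \ \vartheta(\prec,V,z).\]
Let $\varphi$ have global symbols $\prec$ and $V$, besides those for arithmetic, and one local symbol $H$. It is the conjunction of the definitions of arithmetic, $\vartheta(\prec,V,Z)$, and \eqref{rec}. In \eqref{rec}, $p$ is a free variable $v_i$ and $q$ is a bound variable $v_j$. Thus the existential formula in \eqref{rec}, say $\exists v_j\psi$, is the only existential subformula of $\varphi$ that contains $H$.

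The specification $\varphi$ has a realization. In every realization, ${\prec}={\prec^*}$ and $y(z)=H_z$. We show that $\Pi_\varphi$ has rank exactly $\alpha$. We use the fact that, since $\alpha$ is infinite,
\begin{equation}\label{absorb}
m+\xi<\alpha\qquad\text{for all }m<\omega\text{ and }\xi<\alpha.
\end{equation}

\emph{The rank is at least $\alpha$.} Suppose $\Pi_\varphi\in\BC_\beta(\F_2)$ with $\beta<\alpha$. By Corollary~\ref{sound}, every $\mathcal H_p$ is $\Del^0_{3+\beta}$. By \eqref{absorb} we can take $|p|=3+\beta$, contradicting Lemma~\ref{levels}(b).

\emph{The rank is at most $\alpha$.} Fix a realization, and use the labels from Lemma~\ref{chart} and \eqref{honest}. We must make all fibers $\Del^0_{1+\alpha}=\Del^0_\alpha$. The first two layers, the sets $E_{ij}$, and the sets for symbols and subformulas not involving $H$ lie in finite levels of the Borel hierarchy. By Lemma~\ref{reach}(a), so do the auxiliary labels for those subformulas.

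Let $N$ be as in Lemma~\ref{chart}(iv). For $p\in\Z$ put $\eta_p=N+1+|p|$; by \eqref{absorb}, $\eta_p<\alpha$. By Lemma~\ref{levels}(a), the set $\{x\in Y:z(x)\in\mathcal H_p\}$ is $\Sig^0_{\eta_p}$, and hence $\Del^0_\alpha$.

We use the following gluing principle. Suppose a space is partitioned into countably many $\Del^0_\alpha$ pieces, and a finite-valued map has $\Del^0_\alpha$ fibers on each piece. Then all its fibers are $\Sig^0_\alpha$, and therefore $\Del^0_\alpha$. Splitting $Y$ according to the value of $n_1$, $n_i$ or $n_j$ shows that $D_H$, $Q_{H(v_i)}$ and $Q_{H(v_j)}$ are $\Del^0_\alpha$.

Next let $Y_p=\{x\in Y:n_i(x)=p\}$. This set is $\{t,s_j,a_j\}$-invariant, and
\[Q_\psi\cap Y_p=\bigcup_{q:\,|q|<|p|}\{x\in Y_p:n_j(x)=q,\ \langle p,q\rangle\in z(x),\ z(x)\notin\mathcal H_q\}.\]
The $q$th set in this union is $\mathbf\Pi^0_{\eta_q}$, and $\eta_q<\eta_p$. So $Q_\psi\cap Y_p$ is $\Sig^0_{\eta_p}$. Apply Lemma~\ref{reach}(a) to it, separately for each $p$, and use the resulting labels on $Y_p$. On $Y_p$, the set $Q_{\exists v_j\psi}$ and the fibers of its auxiliary labels are then in $\Del^0_{\eta_p+1}\subseteq\Del^0_\alpha$. Make these labels constant off $Y$, and apply the gluing principle.

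All remaining sets $Q_\chi$ are finite Boolean combinations of sets already treated. So $\Pi_\varphi\in\BC_\alpha(\F_2)$.

Together with Section~\ref{upper}, this proves the theorem for $\F_2$. Every countable nonabelian free group contains $\F_2$ and embeds in $\F_2$, so (F1) gives the general case. \qed

\subsection{Proof of Theorem \ref{B}}
By Section~\ref{upper}, $\BOREL(\F_2)$ is $\Sigma^1_2$. Any $\Sigma^1_2$ set $A\subseteq\omega$ has the form
\[A=\{m:\exists V\subseteq\Z\ \ \forall z\subseteq\Z\ \ \vartheta(m,V,z)\}\]
with $\vartheta$ arithmetical. Let $\varphi_m$ express $\vartheta(m,V,Z)$, with $V$ global and no local symbols. Then $\varphi_m$ has a realization if and only if $m\in A$, and the function $y$ in any realization is constant. By \eqref{transfer}, the computable map $m\mapsto\Pi_{\varphi_m}$ reduces $A$ to $\BOREL(\F_2)$. \qed

\subsection{Proof of Theorem \ref{C}}
By a theorem of Kleene \cite[4D]{Mo}, the relation $x\notin\Delta^1_1(z)$ is $\Sigma^1_1$. Write it as the projection of a $\Pi^0_1$ set, and pair $x$ with the witness. This gives a $\Pi^0_1$ set $P\subseteq\Pow(\Z)\times\omega^\omega$ such that every section $P_z$ is nonempty and has no $\Delta^1_1(z)$ member.

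The set $P$ has no Borel uniformization. Indeed, a Borel function is $\Delta^1_1(z)$ for some $z$, and its value at that $z$ is then $\Delta^1_1(z)$. By the Jankov--von Neumann theorem \cite[18.1]{K}, every analytic relation, and so $P$, has a $\sigma(\Sig^1_1)$-measurable uniformization.

Let $\varphi$ say that a local binary symbol is the graph of a member of $P_Z$. By \eqref{transfer}, $\Pi_\varphi\notin\BOREL(\F_2)$. By Proposition~\ref{complete}, it has a $\sigma(\Sig^1_1)$-measurable solution on $F(G)$. Any free Borel action of $\F_2$ restricts to a free Borel action of $G$, which has a Borel equivariant map into $F(G)$ \cite[Proposition 2.3]{W}. Pull the solution back along this map. \qed

\section{Proof of Theorem \ref{D}}

Finite $\alpha$ is covered by Theorem~\ref{A}. Let $\omega\le\alpha<\omega_1$, and let $\prec^*$ be any strict well-ordering of $\omega$ of type $\alpha$. We store $\prec^*$ in the relations of a group.

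Fix a computable bijection $\kappa$ from $\omega^2$ onto the negative integers, and let $A=\{\kappa(i,j):i\prec^*j\}$. Write $z^-$ for the set of negative elements of $z\subseteq\Z$. Let $\varphi$ consist of the definitions of arithmetic and of \eqref{rec}, with $H$ local and with ``$q_0\prec p_0$'' replaced by ``$\kappa(q_0,p_0)\in z$''. Define $|p|$ using $\prec^*$.

On the closed set $\{z:z^-\subseteq A\}$, this is still a recursion on $|p|$. It has a unique solution, and the bound of Lemma~\ref{levels}(a) holds by the same induction. When $z^-=A$, it is the original recursion for $\prec^*$.

\subsection*{The group and the LCL}
Let $k\ge3$, $S$ and the sets $J_i\subseteq S$ be as in Section~\ref{construction}. Add two generators $b,b'$, write $b_m=s_1^{-m}bs_1^m$, and define
\[K=\big\langle s_1,b,b'\ \big|\ [b_m,b']=1\text{ for all }m<0\text{ with }m\notin A\big\rangle.\]
Let $\Gamma_A$ be the free product of $K$ with the free group on $S\setminus\{s_1\}$. Let $G_A=\Gamma_A*\Delta_0*\dots*\Delta_k$. This group is finitely generated.

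Define an LCL $\Pi$ on $G_A$ like $\Pi_\varphi$, with two changes. First, the constraint on $\Esc$ is $\Reach_{S\cup\{b,b'\}}(\Al,\Esc)$. Second, there is one more test. Let $\epsilon$ and $\epsilon'$ be the indicator functions of $B_0\setminus B_1$ and $O_1\cap B_2$, respectively.
\begin{enumerate}
\item[(T5)] There is a $t$-invariant test set $C'$. A point $x$ is an alarm if $C'(bx)\ne C'(s_2^{\epsilon(x)}x)$ or $C'(b'x)\ne C'(s_3^{\epsilon'(x)}x)$.
\end{enumerate}

\subsection*{The rank is at most $\alpha$}
Run the proof of Lemma~\ref{chart} on $F(G_A)$, discarding $\Gamma_A$-orbits, and add a fifth stage. On each orbit left after Stage 4, consider the countably many $t$-invariant sets $\{x:n_i(x)=m\}$ and $\{x:m\in z(x)\}$. If one of them would create a (T5) alarm, use the first such set as $C'$ and discard the orbit.

Properties (i)--(iv) hold on the resulting set $Y$. In addition, on $Y$ both $b$ and $b'$ preserve $z$, and they act on $n$ by
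\begin{equation}\label{moves}
b:n\mapsto\begin{cases}n+e_2&\text{if }n_1\in z^-,\\ n&\text{otherwise,}\end{cases}
\qquad
b':n\mapsto\begin{cases}n+e_3&\text{if }n_1=0\text{ and }n_2\ge0,\\ n&\text{otherwise.}\end{cases}
\end{equation}

We claim that $z(x)^-\subseteq A$ for every $x\in Y$. Let $m\in z(x)^-$. Moving $x$ by the generators $s_i$, which preserve $z$, we may assume $n(x)=-e_2$. By \eqref{moves}, $n_3(b'b_mx)=1$ and $n_3(b_mb'x)=0$. So $b_m$ and $b'$ do not commute, and hence $m\in A$.

Thus the recursion has a solution at every value of $z(x)$. This is all that \eqref{honest} and Proposition~\ref{complete} use. The upper bound in Section~\ref{proofA} now applies. The only change is the extra $\Del^0_N$ condition $\kappa(q_0,p_0)\in z(x)$ in the formula for $Q_\psi\cap Y_p$. Hence $\Pi\in\BC_\alpha(G_A)$.

\subsection*{The rank is at least $\alpha$}
Let $s_1$ act on $W$ by adding $e_1$. Let $b$ and $b'$ act on $W$ by \eqref{moves}, with $A$ in place of $z^-$, fixing the coordinate $\nu$. These are permutations, and $b_m$ and $b'$ preserve $n_1$. Where $n_1\ne0$, the map $b'$ is the identity. Where $n_1=0$, the map $b_m$ is the identity if $m\notin A$. So the defining relations hold, and we have an action of $K$ on $W$.

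Let $R_b$ and $R_{b'}$ be the graphs of these permutations. Define $\Hom$ and $\Omega$ as in Section~\ref{soundness}, using $\Gamma_A$ and the generators $S\cup\{b,b'\}$.

Lemma~\ref{mixing} still holds. Indeed, on a coset $K\gamma$, any value at $\gamma$ extends uniquely to a map respecting the relations, through the action of $K$. Contracting each coset $K\gamma$ in the Cayley graph of $\Gamma_A$ gives a tree, by the normal form for free products. Right multiplication by $t$ translates this tree along the line of cosets $Kt^m$. So the proof applies with connected unions of cosets in place of subtrees, taking $T$ to be a finite such union.

Suppose now that $\Pi\in\BC_\beta(G_A)$ with $\beta<\alpha$. Run the proof of Proposition~\ref{sequences} for those sequences $\vec z$ with $z_\nu^-=A$ for all $\nu$. Lemma~\ref{inputs} applies because it holds for any countable group, and Lemma~\ref{noforgery} applies to $\Esc$ because $R_u$ contains $R_b$ and $R_{b'}$. The only new point is (T5). For these sequences,
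\[\pi(bx)=\pi(s_2^{\epsilon(x)}x)\quad\text{and}\quad\pi(b'x)=\pi(s_3^{\epsilon'(x)}x)\qquad\text{for all }x\in\Omega.\]
So there are no (T5) alarms on an invariant comeager set on which $C'$ factors through $\pi$.

For $z\subseteq\omega$, take the constant sequence $z_\nu=A\cup z$. By uniqueness of the recursion, $y_0(\vec z)$ is the set $H_z$ of Lemma~\ref{levels}. Hence $\mathcal H_p\cap\Pow(\omega)$ is $\Del^0_{1+\beta}$ in $\Pow(\omega)$ for every $p$. Taking $|p|=1+\beta<\alpha$ contradicts Lemma~\ref{levels}(b). So $\Pi$ has rank exactly $\alpha$. \qed

\end{document}
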